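\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\En{\mathcal{E}}
\DeclareMathOperator{\Cut}{Cut}
\DeclareMathOperator{\Flow}{Flow}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{obs}[theorem]{Observation}
\newtheorem*{Tenergy}{Theorem \ref{T:energy}}
\newtheorem*{Ttait}{Theorem \ref{T:tait}}
\newtheorem*{Tstable}{Theorem \ref{T:stable}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{move}{Move}

\numberwithin{equation}{section}

\begin{document}

\title{A stable form of Tait's crossing number theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

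\begin{abstract}
Reduced alternating diagrams minimize crossings, and the flyping theorem describes how they are related. We prove that this rigidity persists above the minimum.

First, we assign an energy to each Fox coloring of a diagram and show that alternating diagrams minimize the energy of every coloring separately. Averaging over colorings gives an elementary proof of Tait's crossing number conjecture, with no link polynomials, gauge theory, or Floer homology. Second, we show that any diagram with $k$ extra crossings shares all but $O(k)$ of its crossings with the alternating diagram, as measured by homology in the branched double cover. There is an additive error, which is universally bounded for algebraic and for polyhedral diagrams. The main tool is a link invariant defined as a min--max value of a piecewise-linear function on the signed Tait graph.
\end{abstract}

\maketitle

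\section{Introduction}\label{S:intro}

Tait's first conjecture says that no diagram of a link has fewer crossings than a reduced alternating one. Kauffman, Murasugi, and Thistlethwaite proved it in 1987 with the Jones polynomial \cite{kauff,mur,this}. Menasco--Thistlethwaite then proved that the reduced alternating diagrams of a prime link differ only by flypes, and they asked whether such results can be obtained without polynomials \cite{menthis}.

Greene's characterization of alternating links \cite{greene17} (see also Howie \cite{howie}) led to geometric proofs of the statements that compare two \emph{alternating} diagrams, culminating in Kindred's proof of the flyping theorem \cite{kindred}. These arguments need definite checkerboard surfaces on both sides, so they do not reach a non-alternating competitor. Accordingly, Kindred poses the problem of proving the first conjecture geometrically \cite[\textsection2.3]{kindred}. The polynomial proofs do reach all diagrams, but they say little about what such a diagram looks like. For example, a diagram with $k$ extra crossings has Turaev genus at most $k$ \cite{tur}, but this does not relate its crossings to those of the alternating diagram.

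We compare an alternating diagram with an arbitrary one, crossing by crossing. Consider a Fox coloring $w$ of a diagram $D$ with colors in $\R/\Z$. At each crossing $e$, the colors of the two under-arcs differ from that of the over-arc by $\pm x_e$, where $x_e\in[0,1)$. Define the \emph{energy}
\[\En(D,w)=\sum_e x_e(1-x_e).\]
Reidemeister moves carry colorings to colorings, and they usually change the energy.

\begin{Tenergy}
If $D$ is a connected alternating diagram and $D'$ is any diagram of the same link, then $\En(D,w)\leq\En(D',w)$ for every coloring $w$.
\end{Tenergy}

For instance, for each 3-coloring, the alternating diagram has the fewest crossings at which three colors meet. A suitable average over colorings gives:

\begin{Ttait}[Tait's first conjecture \cite{kauff,mur,this}]
Every reduced alternating diagram realizes the crossing number of its link.
\end{Ttait}

Our proof uses only Reidemeister moves, linear algebra on graphs, and the homology of open subsets of $\R^n$.

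Since Theorem \ref{T:energy} holds for each coloring separately, it also locates the crossings of $D'$. The vertical arc at a crossing lifts to a circle in the double cover $\Sigma(L)$ of $S^3$ branched along $L$. Call the homology class of this circle, taken up to sign, the \emph{class} of the crossing. Let $\ell(D)$ be the number of crossings of $D$ whose class has order less than $1000$.

\begin{Tstable}
Let $D$ be a connected reduced alternating diagram with $c$ crossings, and let $D'$ be any diagram of the same link with $c+k$ crossings. Then all but at most $10^5(k+\ell(D))$ crossings of $D$ can be matched with distinct crossings of $D'$ of the same class.
\end{Tstable}

The term $\ell(D)$ is bounded by a universal constant when $D$ is prime and algebraic, or is built from a single basic polyhedron. It is always bounded in terms of the bridge number (Proposition \ref{P:Low}). Thus, in these families, the number of unmatched crossings does not grow with $c$. The matching also respects the structure of the diagrams. For polyhedral $D$, the two Tait graphs of $D'$ recover the cut space of the Tait graph of $D$ up to $O(k+1)$ dimensions (Corollary \ref{C:Graph}). This is a stable counterpart of the fact that reduced alternating diagrams of the same link have 2-isomorphic Tait graphs \cite{menthis,greene13}.

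The main idea is to modify the Goeritz form $\sum_e\pm x_e^2$ by replacing $x^2$ with its piecewise-linear interpolation at the integers. The modified function still satisfies an exact star--triangle identity (Lemma \ref{L:Star}). Its min--max values therefore give link invariants, whether or not the form is definite. These values are continuous in the uniform norm, and this is what bounds them by the energy of an arbitrary diagram.

Several ingredients have precedents. For alternating diagrams, our invariant reduces to Ozsv\'ath--Szab\'o's formula for the correction terms of $\Sigma(L)$ \cite{os}. Greene analyzed that formula through orientations of the Tait graph \cite{greene13}, as we do in Proposition \ref{P:Sharp}. Ni--Wu used maximal differences of correction terms to bound rational genus \cite{niwu}. N\'emethi's lattice cohomology extracts invariants of plumbed manifolds from sublevel sets \cite{nemethi}, and our min--max value is modeled on Viterbo's spectral invariants \cite{viterbo}. The proof of Theorem \ref{T:stable} uses Riesz products, as in the theory of Sidon sets \cite[\textsection5.7]{rudin}. We do not use any results from Floer theory.

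Section \ref{S:Back} treats Tait graphs and colorings, \textsection\ref{S:Minmax} constructs the invariant, and \textsection\ref{S:Main} proves the main results. Three technical proofs are deferred to \textsection\ref{S:Tech}.

\section{Tait graphs and colorings}\label{S:Back}

\subsection{Basic definitions}

Let $D\subset S^2$ be a connected link diagram with a checkerboard shading. Its \emph{Tait graph} $G=(V,E)$ has a vertex for each black region and an edge for each crossing. Each edge has its usual Goeritz sign $\eta_e=\pm1$. When $D$ is alternating, we choose the shading so that every $\eta_e=1$.

Orient the edges arbitrarily. Define $d:\R^V\to\R^E$ by $(du)_e=u(\text{head }e)-u(\text{tail }e)$, and let $\partial:\R^E\to\R^V$ be its adjoint. Then $\R^E$ is the orthogonal sum of $\Cut(G)=d\,\R^V$ and $\Flow(G)=\ker\partial$, and the latter is the cut space of the planar dual of $G$. Viewing $\eta$ as a diagonal matrix, put
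\[\Lambda=\partial\eta d,\qquad Q(u)=\langle u,\Lambda u\rangle=\sum_e\eta_e(du)_e^2.\]
This is the Goeritz form. We regard it as a form on $U=\R^V/\{\text{constants}\}$.

Let $\Z_0^V$ consist of the integer vectors with sum zero, and let $H=\Z_0^V/\Lambda\Z^V$. The \emph{class} of a crossing $e$ is the image $[e]\in H$ of $\partial e$; its sign depends on the orientation of $e$.\footnote{Classically, $H\cong H_1(\Sigma(L))$, and $[e]$ is the class described in \textsection\ref{S:intro}. Our proofs use only the combinatorial definition.}

\begin{definition}
A \emph{coloring} of $D$ is a homomorphism $H\to\R/\Z$. Equivalently, it is a vector $w\in U$ with $\Lambda w\in\Z^V$, taken modulo $\Z^V$; then $w([e])\equiv(dw)_e$. Its \emph{energy} is
\[\En(D,w)=\sum_e\psi(w([e])),\]
where $\psi$ is the function of period $1$ with $\psi(x)=x(1-x)$ on $[0,1]$.
\end{definition}

This agrees with \textsection\ref{S:intro} by the usual correspondence between Fox and Dehn colorings. Given a Fox coloring, label the regions so that the two labels along each strand add up to its color. The black labels form a coloring $w$, and at each crossing $e$ the under-colors differ from the over-color by $\pm w([e])$. This identifies colorings with Fox colorings modulo constants.

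The function $\psi(x)$ is a concave increasing function of the distance from $x$ to $\Z$, and it vanishes on $\Z$. Hence
\begin{equation}\label{E:Subadd}
|\psi(x+y)-\psi(x)|\leq\psi(y).
\end{equation}

\subsection{Reidemeister moves}\label{S:Moves}

From now on, assume that $Q$ is nondegenerate, that is, $H$ is finite. This holds for every connected alternating diagram. The group of Fox colorings modulo constants is a link invariant, and it is infinite for a disconnected diagram. Therefore every diagram of our link is connected and has a nondegenerate Goeritz form.

Carrying the shading along, each Reidemeister move changes the signed graph $G$ by one of the following moves $G\to G'$ or its inverse \cite{yk}.

\begin{move}\label{M:1}
Delete a loop, or delete two parallel edges of opposite signs.
\end{move}

\begin{move}\label{M:2}
Delete a vertex $v$ of degree one, joined to a vertex $a$ by an edge of sign $\epsilon$.
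\end{move}

\begin{move}\label{M:3}
Suppose $v$ has degree three, with edges of sign $\epsilon$ to $a$ and $b$ and an edge of sign $-\epsilon$ to $c$. Delete $v$, and add an edge $ab$ of sign $\epsilon$ and edges $ac$, $bc$ of sign $-\epsilon$. The vertices $a,b,c$ need not be distinct.
\end{move}

\begin{move}\label{M:4}
Suppose $v$ has degree two, with a positive edge to $a$ and a negative edge to $b\neq a$. Delete $v$ and identify $a$ with $b$.\footnote{If $a=b$, the Reidemeister move would disconnect the diagram.}
\end{move}

Each move induces the usual isomorphism between groups of Fox colorings. In our notation, it forgets the value at $v$. Whenever we compare two diagrams of a link, we fix a sequence of Reidemeister moves between them and use it to identify their colorings, and hence their groups $H$.

\subsection{Crossing classes in alternating diagrams}\label{S:Classes}

In \textsection\ref{S:Classes}, the diagram $D$ is connected, reduced, and alternating, so $G$ has no loops or bridges.

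For each edge $e$, let $w^e\in U$ solve $\Lambda w^e=\partial e$. Then $w^e$ represents a coloring, and $dw^e$ is the orthogonal projection of $e$ to $\Cut(G)$. Write $Y(e,f)=(dw^e)_f$. This is the current through $f$ when a unit current is driven between the ends of $e$, and it is symmetric in $e$ and $f$. Since $e$ is neither a loop nor a bridge,
\begin{equation}\label{E:Current}
0<\sum_fY(e,f)^2=Y(e,e)<1.
\end{equation}

\begin{lemma}\label{L:Pair}
There are colorings $w_1,w_2$ such that no crossing $e$ has $w_1([e])=w_2([e])=0$.
\end{lemma}

\begin{proof}
Call such a crossing \emph{dead}. Choose $w_1,w_2$ with as few dead crossings as possible, and suppose that $e$ is dead. Add independent, uniformly random multiples of $w^e$ to $w_1$ and $w_2$. A crossing $f$ with $Y(e,f)=0$ is unaffected.

If $Y(e,f)\neq0$, then $Y(e,f)$ has order at least $1/|Y(e,f)|$ in $\R/\Z$. Thus $f$ is now dead with probability at most $Y(e,f)^2$. By \eqref{E:Current}, there is an outcome in which no such $f$ is dead. Since $e$ is one of these crossings, this contradicts minimality.
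\end{proof}

\begin{lemma}\label{L:Relation}
Suppose $r\in\{0,\pm1\}^E$ satisfies $\sum_er_e[e]=0$. Then $r=x+y$, where $x\in\Cut(G)$ and $y\in\Flow(G)$ have disjoint supports.
\end{lemma}

\begin{proof}
Write $\partial r=\Lambda u$ with $u\in\Z^V$. Put $x=du$ and $y=r-x\in\Flow(G)$. Then $0=\langle x,y\rangle=\sum_ex_e(r_e-x_e)$. No term is positive, since $x_e\in\Z$ and $|r_e|\leq1$. Hence every term vanishes.
\end{proof}

A subset of $H$ is \emph{quasi-independent} if it satisfies no nontrivial relation with coefficients in $\{0,\pm1\}$.

\begin{lemma}\label{L:Nine}
Any set of crossing classes of $D$ which are distinct up to sign can be partitioned into nine quasi-independent sets, some possibly empty.
\end{lemma}

\begin{proof}
Choose one edge for each class. Two edges that are parallel in $G$ or in its dual have the same class up to sign. Thus the chosen edges form a simple planar graph both in $G$ and in its dual. The edges of a simple planar graph can be partitioned into three forests \cite{nash}. Intersecting the two partitions gives nine sets, none of which supports a nonzero vector of $\Flow(G)$ or of $\Cut(G)$. Now apply Lemma \ref{L:Relation}.
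\end{proof}

Recall that $\ell(D)$ counts the crossings $e$ with $\ord[e]<1000$.

\begin{prop}\label{P:Low}
With $D$ as above:
\begin{enumerate}[label=(\Alph*)]
\item If $H$ is generated by $r$ elements, then $\ell(D)\leq1000^{r+3}$. In particular, this holds if the bridge number is at most $r+1$.
\item Suppose that $G$ is $2$-connected and series--parallel, or that $G$ is obtained from a $3$-connected graph by replacing edges with two-terminal series--parallel networks. Then $\ell(D)<2\cdot10^6$.
\end{enumerate}
\end{prop}

See \textsection\ref{S:LowProof} for the proof.

\section{A min--max invariant}\label{S:Minmax}

\subsection{The critical level of a function}

Given a continuous function $f:\R^n\to\R$, write $f^t=\{f<t\}$. We use reduced homology with $\Z/2$ coefficients, with the convention that $\widetilde H_{-1}(\varnothing)=\Z/2$.

\begin{definition}
The \emph{critical level} $\gamma(f)$ is the infimum of those $t$ for which $\widetilde H_*(f^s)\to\widetilde H_*(f^t)$ is zero for some $s\leq t$.
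\end{definition}

\begin{obs}\label{O:Level}
The critical level has the following properties.
\begin{enumerate}[label=(\Alph*)]
\item If $f$ is bounded below, then $\gamma(f)=\inf f$.
\item If $f$ is a nondegenerate quadratic form, then $\gamma(f)=0$.
\item If $|f-g|\leq C$ everywhere, then $\gamma(f)\leq\gamma(g)+C$.
\end{enumerate}
\end{obs}

\begin{proof}
For (A), take $s$ with $f^s=\varnothing$. For (B), the sets $f^t$ with $t>0$ are star-shaped. The inclusions among those with $t\leq0$ are homotopy equivalences of (possibly empty) spheres. For (C), use $f^{s-C}\subset g^s\subset g^t\subset f^{t+C}$.
\end{proof}

Put $\varphi(x)=x^2+\psi(x)$. This is the convex piecewise-linear function that interpolates $x^2$ at the integers. Note that $\varphi(x)\geq|x|$.

Call a continuous function $F(y,x)$ on $\R^n\times\R$ a \emph{well} if $F-x^2+x$ is bounded and, for each $y$, the function $F(y,\cdot)$ is first nonincreasing and then nondecreasing, with minimum value $0$. For example, $\varphi(x)-x$ is a well. The next two lemmas are proved in \textsection\ref{S:TechMinmax}.

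\begin{lemma}\label{L:Elim}
Let $g:\R^n\to\R$ be continuous. Then $\gamma(f)=\gamma(g)$ in each of the following cases:
\begin{enumerate}[label=(\Alph*)]
\item $f(y,x)=g(y)\pm F(y,x)$, where $F$ is a well.
\item $f(y,z,x)=h(y,z)+\varphi(x)-\varphi(x-z)$, where $x,z\in\R$, and $h$ is continuous with $h(y,0)=g(y)$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Star--triangle identity]\label{L:Star}
The following function is a well in the variable $x$:
\begin{align*}
F(\alpha,\beta,x)={}&\varphi(x+\alpha)+\varphi(x+\beta)-\varphi(x+\alpha+\beta)-x\\
&-\bigl(\varphi(\alpha-\beta)-\varphi(\alpha)-\varphi(\beta)\bigr).
\end{align*}
If $\varphi$ is replaced by the squaring function, this expression becomes $x^2-x$.
\end{lemma}

\subsection{The invariant}

Let $D$ be any diagram as in \textsection\ref{S:Moves}. Call $\kappa\in\Z_0^V$ \emph{characteristic} if $\kappa_v\equiv\deg v\pmod 2$ for all $v$. For such $\kappa$, define $\Phi_\kappa:U\to\R$ by
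\[\Phi_\kappa(u)=\sum_e\eta_e\,\varphi((du)_e)-\langle\kappa,u\rangle.\]
Its \emph{quadratic part} $Q(u)-\langle\kappa,u\rangle$ has a unique critical point $p_\kappa$, given by $2\Lambda p_\kappa=\kappa$, with critical value $-Q(p_\kappa)$. Define
\[\delta(\kappa)=\gamma(\Phi_\kappa)+Q(p_\kappa).\]
Translating the variable by $p_\kappa$ shows that $\delta(\kappa)$ is the critical level of
\begin{equation}\label{E:Centered}
u\longmapsto Q(u)+\sum_e\eta_e\,\psi\bigl((du)_e+(dp_\kappa)_e\bigr).
\end{equation}
Thus $\delta(\kappa)$ is finite, by Observation \ref{O:Level}. It depends only on $p_\kappa$ modulo $\Z^V$, that is, on $\kappa$ modulo $2\Lambda\Z^V$.

If $\kappa_1$ and $\kappa_2$ are characteristic, then $p_{\kappa_2}-p_{\kappa_1}$ represents a coloring, and every coloring arises in this way.

\begin{definition}
For a coloring $w$ of $D$, let $M(D,w)$ be the maximum of $\delta(\kappa_2)-\delta(\kappa_1)$ over all pairs such that $p_{\kappa_2}-p_{\kappa_1}$ represents $w$.
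\end{definition}

\begin{prop}\label{P:Upper}
Every diagram satisfies $M(D,w)\leq\En(D,w)$.
\end{prop}

\begin{proof}
By \eqref{E:Subadd}, the functions \eqref{E:Centered} for $\kappa_1$ and $\kappa_2$ differ everywhere by at most $\sum_e\psi((dw)_e)$. Apply Observation \ref{O:Level} (C).
\end{proof}

\begin{theorem}\label{T:Invariant}
$M(D,w)$ is unchanged by Reidemeister moves.
\end{theorem}

\begin{proof}
Move \ref{M:1} changes neither $Q$ nor the functions $\Phi_\kappa$. For each of the other moves $G\to G'$, we normalize $\kappa_v$ by adding an element of $2\Lambda\Z^V$ to $\kappa$. We then define a characteristic vector $\kappa'$ for $G'$. Primes refer to $G'$, and $1_a$ is the basis vector at $a$.

In Move \ref{M:2}, $\kappa_v$ is odd and $\Lambda_{vv}=\epsilon$, so we can arrange that $\kappa_v=\epsilon$. Put $\kappa'=\kappa-\epsilon(1_v-1_a)$. Use the coordinates $y=u|_{V'}\in U'$ and $x=u_v-u_a$ on $U$. Then
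\[\Phi_\kappa=\Phi'_{\kappa'}(y)+\epsilon\,(\varphi(x)-x).\]

In Move \ref{M:3}, we can again arrange that $\kappa_v=\epsilon$. Put
\[\kappa'=\kappa-\epsilon(1_v-1_a-1_b+1_c),\qquad y=u|_{V'},\qquad x=u_v-u_a-u_b+u_c.\]
With $F$ as in Lemma \ref{L:Star},
\[\Phi_\kappa=\Phi'_{\kappa'}(y)+\epsilon\,F(u_a-u_c,\,u_b-u_c,\,x).\]
In both cases, Lemma \ref{L:Elim} (A) gives $\gamma(\Phi_\kappa)=\gamma(\Phi'_{\kappa'})$. The quadratic parts differ by $\epsilon(x^2-x)$. Hence $p_\kappa$ restricts to $p_{\kappa'}$, and $\delta(\kappa)=\delta'(\kappa')+\epsilon/4$.

In Move \ref{M:4}, $\kappa_v$ is even and $\Lambda_{va}=-1$, so we can arrange that $\kappa_v=0$. Let $\kappa'$ equal $\kappa_a+\kappa_b$ at the merged vertex and agree with $\kappa$ elsewhere. Let $y$ be the restriction of $u$ to $V\setminus\{v,b\}\cong V'$, and put $z=u_b-u_a$ and $x=u_v-u_a$. Then
\[\Phi_\kappa=h(y,z)+\varphi(x)-\varphi(x-z),\qquad h(y,0)=\Phi'_{\kappa'}(y),\]
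so Lemma \ref{L:Elim} (B) applies. The variable $x$ enters the quadratic part only through the term $2xz$, so the critical point has $z=0$. Hence $p_\kappa$ restricts to $p_{\kappa'}$, and $\delta(\kappa)=\delta'(\kappa')$.

In each case, every characteristic vector of $G'$ arises as some $\kappa'$. The move carries the coloring $p_{\kappa_2}-p_{\kappa_1}$ to $p_{\kappa_2'}-p_{\kappa_1'}$, and it changes $\delta$ by a constant. Since the move is a bijection on colorings, it preserves $M$.
\end{proof}

\begin{prop}\label{P:Sharp}
If $D$ is alternating, then $M(D,w)=\En(D,w)$.
\end{prop}

\begin{proof}
For any $\sigma\in\{\pm1\}^E$, the vector $\kappa=\partial\sigma$ is characteristic, and
\[\Phi_\kappa(u)=\sum_e\bigl(\varphi((du)_e)-\sigma_e(du)_e\bigr)\geq0=\Phi_\kappa(0).\]
Thus $\delta(\kappa)=Q(p_\kappa)$, by Observation \ref{O:Level} (A).

Represent $w$ by a vector in $[0,1)^V$, and put $x=dw$, so that each $|x_e|<1$. The vector $\partial x=\Lambda w$ is integral. By the integrality theorem for network flows, there is an $n\in\Z^E$ with $\partial n=\partial x$ and $\lfloor x_e\rfloor\leq n_e\leq\lceil x_e\rceil$ for all $e$.

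Choose $\sigma\in\{\pm1\}^E$ with $\sigma_ex_e=|x_e|$. Then each $n_e\in\{0,\sigma_e\}$, so $\sigma-2n\in\{\pm1\}^E$ as well. Put $\kappa_2=\partial\sigma$ and $\kappa_1=\partial(\sigma-2n)=\kappa_2-2\Lambda w$. Then $p_{\kappa_1}=p_{\kappa_2}-w$, and
\[\delta(\kappa_2)-\delta(\kappa_1)=\langle\kappa_2,w\rangle-Q(w)=\sum_e\bigl(|x_e|-x_e^2\bigr)=\En(D,w).\]
Proposition \ref{P:Upper} gives the reverse inequality.
\end{proof}

\section{Main results}\label{S:Main}

\subsection{Minimal energy and minimal crossing number}

\begin{theorem}\label{T:energy}
If $D$ is a connected alternating diagram and $D'$ is any diagram of the same link, then $\En(D,w)\leq\En(D',w)$ for every coloring $w$.
\end{theorem}

\begin{proof}
By Proposition \ref{P:Sharp}, Theorem \ref{T:Invariant}, and Proposition \ref{P:Upper},
\[\En(D,w)=M(D,w)=M(D',w)\leq\En(D',w).\qedhere\]
\end{proof}

The mean of $\psi$ over $\R/\Z$ is $1/6$, but its mean over a finite subgroup is slightly smaller. Pairs of colorings correct this exactly.

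\begin{lemma}\label{L:Sixth}
For each $m>1$, the mean of $\psi(x_1)$ over the elements $(x_1,x_2)$ of order exactly $m$ in $(\R/\Z)^2$ is $1/6$.
\end{lemma}

\begin{proof}
There are $m^2-1$ nonzero elements of order dividing $m$. The sum of $\psi(x_1)$ over them is $m\sum_{j=0}^{m-1}\psi(j/m)=(m^2-1)/6$. Now induct on $m$.
\end{proof}

\begin{theorem}[Tait's first conjecture \cite{kauff,mur,this}]\label{T:tait}
Every reduced alternating diagram realizes the crossing number of its link.
\end{theorem}

\begin{proof}
Let $D$ be reduced and alternating, and let $D'$ represent the same link. By treating separately the sublinks given by the connected components of $D$, we may assume that $D$ is connected.

Take $w_1,w_2$ from Lemma \ref{L:Pair}, and put $\pi=(w_1,w_2):H\to(\R/\Z)^2$. Choose $g$ uniformly from $SL_2(\Z/|H|)$, and let $w$ be the first coordinate of $g\circ\pi$. If $\pi(h)$ has order $m$, then $g\pi(h)$ is uniformly distributed among the elements of order $m$. Thus the expected value of $\psi(w(h))$ is $1/6$ when $\pi(h)\neq0$, and it is $0$ otherwise. Every crossing $e$ of $D$ has $\pi([e])\neq0$, so Theorem \ref{T:energy} gives
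\[c(D)=6\,\mathbb{E}[\En(D,w)]\leq6\,\mathbb{E}[\En(D',w)]\leq c(D').\qedhere\]
\end{proof}

\subsection{Stability}

\begin{theorem}\label{T:stable}
Let $D$ be a connected reduced alternating diagram with $c$ crossings, and let $D'$ be any diagram of the same link with $c+k$ crossings. Then all but at most $10^5(k+\ell(D))$ crossings of $D$ can be matched with distinct crossings of $D'$ of the same class.
\end{theorem}

\begin{proof}
Match as many crossings as possible. Let $Z$ and $Z'$ be the multisets of classes of the unmatched crossings of $D$ and $D'$. They have $N$ and $N+k$ elements, where $k\geq0$ by Theorem \ref{T:tait}. No element of $Z'$ lies in $\pm Z$, and $0\notin Z$ by Lemma \ref{L:Pair}. Canceling the matched terms in Theorem \ref{T:energy} gives
\begin{equation}\label{E:Unmatched}
\sum_{h\in Z}\psi(w(h))\leq\sum_{h\in Z'}\psi(w(h))\qquad\text{for every coloring }w.
\end{equation}
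We average this against a density that favors the left side.

For a quasi-independent set $S\subset H$ and $|t|\leq1/2$, consider the Riesz product
\[R_{S,t}(w)=\prod_{h\in S}\Bigl(1+t\sum_{g\in\{h,-h\}}e^{2\pi iw(g)}\Bigr)\geq0.\]
The inner sum has one term when $h=-h$. The Fourier coefficient of $R_{S,t}$ at $g\in H$ has the form $\sum_jn_j(g)t^j$, with integers $n_j(g)\geq0$. By quasi-independence, the coefficient at $0$ is $1$. Thus $R_{S,t}$ is a probability density with respect to the uniform measure on colorings, and its coefficients have absolute value at most $1$. Taking $t=1/2$ gives $n_j(g)\leq2^j$.

Choose one element of $Z$ from each class up to sign, and use Lemma \ref{L:Nine} to partition these elements into $S_1,\dots,S_9$. Put $\tau=10^{-3}$ and $\rho=\frac19\sum_iR_{S_i,-\tau}$. Then $\rho$ is a probability density. Since $\sum_{j\geq2}(2\tau)^j\leq5\tau^2$, its coefficients satisfy
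\[\widehat\rho(0)=1,\qquad\Bigl|\widehat\rho(g)+\frac\tau9\,\mathbf{1}_{\pm Z}(g)\Bigr|\leq5\tau^2\quad\text{for }g\neq0.\]

Let $\mu(h)$ be the mean of $\psi(w(h))$ with respect to $\rho$. The Fourier series $\psi(x)=\frac16-\sum_{n\geq1}\frac{\cos2\pi nx}{\pi^2n^2}$ gives
\[\mu(h)=\frac16-\sum_{n\geq1}\frac{\widehat\rho(nh)}{\pi^2n^2}.\]
For $h\in Z$, the indicator function contributes at $n=1$, and $nh=0$ exactly when $\ord h$ divides $n$. For $h\in Z'$, the indicator can contribute only when $n\geq2$. Therefore
\begin{align*}
\mu(h)&\geq\frac16+\frac{\tau}{9\pi^2}-\frac{5\tau^2}6-\frac1{6(\ord h)^2}&&\text{for }h\in Z,\\
\mu(h)&\leq\frac16+\frac\tau9\Bigl(\frac16-\frac1{\pi^2}\Bigr)+\frac{5\tau^2}6<0.17&&\text{for }h\in Z'.
\end{align*}
Also, $\sum_{h\in Z}(\ord h)^{-2}\leq\ell(D)+10^{-6}N$. Averaging \eqref{E:Unmatched} now yields
\[N\left(\frac\tau9\Bigl(\frac2{\pi^2}-\frac16\Bigr)-\frac{5\tau^2}3-\frac{10^{-6}}6\right)\leq0.17\,k+\frac{\ell(D)}6.\]
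Since $2/\pi^2-1/6>0.035$, the coefficient of $N$ exceeds $2\cdot10^{-6}$. Hence $N\leq10^5(k+\ell(D))$.
\end{proof}

\subsection{Recovering the Tait graph}

Keep the setup of Theorem \ref{T:stable}, and let $G=(V,E)$ and $G'=(V',E')$ be the Tait graphs of $D$ and $D'$. Orient matched edges so that their classes are equal, and identify them. Thus $E\cap E'$ is the set of matched crossings.

Put $n=k+\ell(D)+1$. For subspaces $A,B\subset\R^{E\cup E'}$, write $A\approx B$ if $A\cap B$ has codimension $O(n)$ in both. All implied constants are universal.

\begin{cor}\label{C:Graph}
Suppose that $G$ and its dual are simple graphs. Then there are disjoint sets $E_1,E_2$ of matched crossings, together containing all but $O(n)$ crossings of each diagram, such that
\[\Cut(G)\approx\bigl(\Cut(G')\cap\R^{E_1}\bigr)\oplus\bigl(\Flow(G')\cap\R^{E_2}\bigr).\]
If $G$ is $3$-connected, then $n=O(k+1)$.
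\end{cor}

Thus $G$ looks like the black Tait graph of $D'$ on $E_1$ and like the white one on $E_2$.

\begin{proof}
Let $\eta$ be the sign matrix of $G'$. Let $J$ be the orthogonal involution of $\R^E$ which is $1$ on $\Cut(G)$ and $-1$ on $\Flow(G)$. Call a region of $D'$ \emph{good} if all of its crossings are matched; all but $O(n)$ regions are good. Let $A$ be spanned by the vectors $d1_v$ of the good black regions, and let $B$ be spanned by the boundary cycles in $G'$ of the good white regions.

Then $A\approx\Cut(G')$ and $B\approx\Flow(G')$ are orthogonal subspaces of $\R^{E\cap E'}$. Moreover, $\eta A\cap B=0$, because the Goeritz form of $D'$ is nondegenerate.

Each vector $r_v=\eta\,d1_v$ with $v$ good gives a relation among the crossing classes. By Lemma \ref{L:Relation}, $Jr_v$ is obtained from $r_v$ by changing some signs. For $v\neq v'$, no term of $\langle r_v,r_{v'}\rangle$ is positive. Since $J$ preserves this inner product, the sign changes agree on the edges shared by $r_v$ and $r_{v'}$. Hence $J$ agrees on $\eta A$ with a diagonal sign matrix $S$. The same argument, with the white regions coherently oriented, shows that $J$ agrees on $B$ with a diagonal sign matrix $T$.

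Put $P=(S-T)/2$. For $a\in A$ and $b\in B$, the symmetry and orthogonality of $J$, applied to $\eta a$ and $b$, give
\[\langle P\eta a,b\rangle=0=\langle P^2\eta a,b\rangle.\]
Say that an operator \emph{nearly preserves} $A$ if it maps a subspace of codimension $O(n)$ in $A$ into $A$. Since $B^\perp\approx A$ and $A^\perp\approx B$, the operators $P\eta$ and $P^2\eta$ nearly preserve both $A$ and $B$. So does their product $P$.

Let $E_1,E_2,E_0$ be the sets on which $P$ equals $1,-1,0$, respectively. Put $A_i=A\cap\R^{E_i}$ and $B_i=B\cap\R^{E_i}$. The three coordinate projections are quadratic polynomials in $P$, so $A\approx\bigoplus A_i$ and $B\approx\bigoplus B_i$. Also, $\eta A_i\approx A_i$ for $i=1,2$. Counting dimensions gives $\eta A_i\oplus B_i\approx\R^{E_i}$ for each $i$.

On $E_0$ we have $S=T$, so $J$ agrees with $S$ on a subspace of codimension $O(n)$ in $\R^{E_0}$. Hence the edges of $E_0$ with $S=-1$ span a subgraph of $G$ whose spanning forests have $O(n)$ edges. The same holds for the edges with $S=1$ in the dual graph. Both graphs are simple and planar, so $|E_0|=O(n)$.

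Finally, $J$ is $1$ on $\eta A_1\oplus B_2$ and $-1$ on $\eta A_2\oplus B_1$. These two spaces together have codimension $O(n)$ in $\R^E$. Therefore $\Cut(G)\approx A_1\oplus B_2$. The last claim follows from Proposition \ref{P:Low} (B).
\end{proof}

Our matching is homological, and we have not removed the term $\ell(D)$ in general. We also do not address Kindred's problems about adequate diagrams and tangles.

\begin{question}
Does Theorem \ref{T:stable} hold without $\ell(D)$? After flypes, can the matched vertical arcs be chosen isotopic in the link exterior?
\end{question}

\section{Proofs of technical results}\label{S:Tech}

\subsection{Eliminating a variable}\label{S:TechMinmax}

\begin{proof}[Proof of Lemma \ref{L:Elim}]
We use the following fact. If $\Omega\subset\R^m\times\R$ is open and its nonempty fibers over $\R^m$ are intervals, then the projection of $\Omega$ to its image is a homotopy equivalence. Indeed, a partition of unity gives a section, and $\Omega$ retracts linearly to this section along the fibers.

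For (A), suppose first that $f=g+F$. The fibers of $f^t$ are intervals, and its image is $g^t$. Thus $\widetilde H_*(f^t)\cong\widetilde H_*(g^t)$, naturally in $t$.

Suppose next that $f=g-F$. Define
\[\Omega^t_\pm=\{(y,x):f(y,x')<t\text{ whenever }\pm(x'-x)\geq0\}.\]
These sets are open, because $f\to-\infty$ as $|x|\to\infty$, locally uniformly in $y$. Each has a nonempty interval as its fiber over every $y$, so each is contractible. Their union is $f^t$, because $f(y,\cdot)$ is first nondecreasing and then nonincreasing. Their intersection is $g^t\times\R$. The Mayer--Vietoris sequence gives $\widetilde H_{*+1}(f^t)\cong\widetilde H_*(g^t)$, naturally in $t$. This includes the case $g^t=\varnothing$.

For (B), the function $\varphi(x)-\varphi(x-z)$ is monotone in $x$, since $\varphi$ is convex. It is unbounded below when $z\neq0$, and it vanishes when $z=0$. Thus forgetting $x$ is a homotopy equivalence from $f^t$ to
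\[\{(y,z):z\neq0\text{ or }g(y)<t\}.\]
This set is the union of the two open sets $\{(y,z):\pm z>0\text{ or }g(y)<t\}$. Again both are contractible, and their intersection is $g^t\times\R$. Thus $\widetilde H_{*+1}(f^t)\cong\widetilde H_*(g^t)$, naturally in $t$.

In all three cases, the isomorphisms commute with the inclusions of sublevel sets, so $\gamma(f)=\gamma(g)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:Star}]
The last claim follows by expanding the squares. Therefore
\begin{align*}
F={}&x^2-x+\psi(x+\alpha)+\psi(x+\beta)-\psi(x+\alpha+\beta)\\
&-\psi(\alpha-\beta)+\psi(\alpha)+\psi(\beta).
\end{align*}
In particular, $F-x^2+x$ is bounded. Since $F$ is symmetric and periodic in $\alpha$ and $\beta$, we may assume that $0\leq\beta\leq\alpha<1$.

Away from the integers, $\varphi'(x)=2\lfloor x\rfloor+1$. Hence the slope of $F$ in $x$ is $2s(x)$, where
\[s(x)=\lfloor x+\alpha\rfloor+\lfloor x+\beta\rfloor-\lfloor x+\alpha+\beta\rfloor.\]
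We have $s\in\{-1,0\}$ on $[0,1-\alpha)$, then $s=0$ on $[1-\alpha,1-\beta)$, and $s\in\{0,1\}$ on $[1-\beta,1)$. Since $s(x+1)=s(x)+1$, it follows that $s\leq0$ for all $x<1-\alpha$ and $s\geq0$ for all $x\geq1-\alpha$. The minimum value is therefore
\[F(\alpha,\beta,1-\alpha)=-\psi(\alpha)+\psi(\beta-\alpha)-\psi(\beta)-\psi(\alpha-\beta)+\psi(\alpha)+\psi(\beta)=0.\qedhere\]
\end{proof}

\subsection{Crossings of small order}\label{S:LowProof}

\begin{proof}[Proof of Proposition \ref{P:Low}]
Say that edges $e$ and $f$ \emph{interact} if $Y(e,f)\neq0$. Since $Y(e,f)\equiv w^e([f])$, this implies that $|Y(e,f)|\geq1/\ord[f]$. By \eqref{E:Current},
\begin{equation}\label{E:Orders}
\sum_{f\text{ interacts with }e}(\ord[f])^{-2}<1.
\end{equation}

For (A), if $[f]=\pm[e]$, then $Y(e,f)\equiv\pm Y(e,e)\not\equiv0$. Hence a class of order $m$ belongs to fewer than $m^2$ crossings. The group $H$ has at most $m^r$ elements of order $m$. Sum over $m<1000$.

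For (B), by \eqref{E:Orders} it suffices to find two edges such that every edge interacts with one of them. In a $2$-connected series--parallel graph, deleting an edge leaves a two-terminal series--parallel network between its ends. Thus any two edges interact, even if the edges have arbitrary positive conductances. This settles the first case.

In the second case, let $G$ be obtained from the simple $3$-connected planar graph $G_0$ by replacing each edge $g$ with a network $T_g$. Planar duality replaces the matrix $Y$ with $I-Y$, so it preserves interaction. By Euler's formula, we may therefore assume that $G_0$ has a vertex $v$ with exactly three edges $g_1,g_2,g_3$. Choose edges $e_1\in T_{g_1}$ and $e_2\in T_{g_2}$.

Let $f\in T_g$ be any edge, and let $s,t$ be the ends of $g$. Replacing the complement of $T_g$ by one equivalent resistor gives a $2$-connected series--parallel graph. Hence $f$ interacts with every edge of $T_g$, and $w^f(s)\neq w^f(t)$. In particular, we are done if $g\in\{g_1,g_2\}$. If $g=g_3$, then a nonzero current leaves $T_g$ at $v$. It passes through $T_{g_1}$ or $T_{g_2}$, hence through $e_1$ or $e_2$.

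Otherwise $v\neq s,t$, and we follow an argument of Tutte \cite{tutte}. On $G_0$, the function $w^f$ is harmonic away from $s$ and $t$ for suitable positive conductances. Call a vertex \emph{flat} if all of its neighbors share its value. If $f$ interacts with neither $e_1$ nor $e_2$, then $v$ is flat.

Let $\lambda=w^f(v)$. Since $G_0$ is $2$-connected, the maximum principle shows that $\lambda$ lies strictly between $w^f(s)$ and $w^f(t)$. It also shows that the vertices with values above $\lambda$ span a connected subgraph, as do those with values below $\lambda$. Let $K$ be the component of $v$ in the subgraph spanned by the flat vertices. By $3$-connectivity, $K$ has at least three neighbors. Each has value $\lambda$ and is not flat, so each has a higher and a lower neighbor. These three vertices and the three connected subgraphs form a $K_{3,3}$ minor of $G_0$, contradicting planarity.
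\end{proof}

\end{document}
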